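\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\rk}{\mathrm{rank}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\tH}{\widetilde{H}}

\begin{document}

\title{Vanishing of $\mu$-invariants in pro-$p$ towers\\
and the mod $p$ homology of hyperbolic three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a finite complex satisfies L\"uck approximation with $\F_p$-coefficients along every torsion-free pro-$p$ analytic tower, once $p$ exceeds an explicit bound depending only on the complex. For a hyperbolic three-manifold $M$ and a faithful tower, the bound can be taken to be $\exp(\vol(M)/6\pi)$. For these towers and primes, this proves the conjecture of Calegari and Emerton that mod $p$ homology grows sublinearly, or equivalently that completed homology has no $p$-torsion. For other towers the conjecture remains open in general, and we bound the exponent of the torsion in terms of the volume.

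\tableofcontents
\end{abstract}

\section{Introduction}

\subsection{Background and results}

L\"uck's approximation theorem \cite{Lu1} says that the rational Betti numbers of a tower of finite regular covers, divided by the degree, converge to $L^2$-Betti numbers. Much less is known about Betti numbers mod $p$. The best understood towers are the \emph{$p$-adic analytic} ones, which Calegari and Emerton \cite{CE1,CE2,CE3} studied through their completed homology. In such a tower the normalized mod $p$ Betti numbers converge, and the limit is the rank of a module over an Iwasawa algebra \cite{BLLS}. The problem is to compute this rank. It exceeds the $L^2$-Betti number exactly when a noncommutative analogue of Iwasawa's $\mu$-invariant is nonzero. Here we prove a vanishing theorem for these invariants which is uniform in the tower.

Let $X$ be a finite connected CW complex with fundamental group $\Gamma$, and let $p$ be a prime. By a \emph{tower} we mean a homomorphism
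\[
\phi:\Gamma\to\GL_N(\Z_p)
\]
with infinite image; it is \emph{faithful} if $\phi$ is injective. Let $G$ be the closure of $\phi(\Gamma)$, a compact $p$-adic analytic group of some dimension $d\geq1$. Set
\[
G_n=\ker\bigl(G\to\GL_N(\Z/p^n)\bigr),\qquad I_n=[G:G_n],
\]
and let $X_n$ be the cover of degree $I_n$ with fundamental group $\phi^{-1}(G_n)$. The completed homology groups
\[
\tH_k=\varprojlim_n H_k(X_n,\Z_p),\qquad \tH_k(\F_p)=\varprojlim_n H_k(X_n,\F_p)
\]
are finitely generated modules over $\Lambda=\Z_p[[G]]$ and $\Omega=\F_p[[G]]$, respectively. Write $\beta_k$ and $\beta_k(\F_p)$ for their ranks. These are the limits of $b_k(X_n,\Q)/I_n$ and $b_k(X_n,\F_p)/I_n$, and $\beta_k$ is the $L^2$-Betti number of the cover of $X$ with deck group $\phi(\Gamma)$. Write $\mu_k$ for the $\mu$-invariant of $\tH_k$, whose definition we recall in \S2.1.

Two more numbers enter the statements. The first is
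\[
a(G)=\min\{[G:H] : H\subset G\text{ is open, torsion-free and pro-}p\}.
\]
If $G$ is pro-$p$ and $p>N+1$ then $a(G)=1$, because $\GL_N(\Q_p)$ has no element of order $p$. The second depends only on $X$. For a cell $\sigma$, let $\|\partial\sigma\|$ be the sum of the absolute values of the coefficients in the cellular boundary of a lift of $\sigma$ to the universal cover, and set
\[
D_k(X)=\prod_{\dim\sigma=k+1}\max(1,\|\partial\sigma\|),\qquad D(X)=\max_k D_k(X).
\]

\medskip
\noindent\textbf{Theorem 1.1.} \emph{For every tower and every $k\geq0$, the following hold.}

\emph{i. We have}
\[
\beta_k(\F_p)=\beta_k+\rk_\Omega\,\tH_k[p]+\rk_\Omega\,\tH_{k-1}[p].
\]
\emph{Moreover $\beta_k(\F_p)=\beta_k$ if and only if $\mu_k=\mu_{k-1}=0$.}

\emph{ii. The number $a(G)\mu_k$ is an integer, and}
\[
p^{\mu_k}\ \leq\ \liminf_{n\to\infty}|H_k(X_n,\Z)_{\tors}|^{1/I_n}\ \leq\ D_k(X).
\]

\medskip
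The last bound involves neither $p$ nor $\phi$, and this yields an approximation theorem in large characteristic.

\medskip
\noindent\textbf{Theorem 1.2.} \emph{Suppose $p>D(X)^{a(G)}$. Then for every $k$ we have $\mu_k=0$ and}
\[
b_k(X_n,\F_p)=\beta_k I_n+O\bigl(I_n^{1-1/d}\bigr).
\]
\emph{In particular, for each prime $p>D(X)$ this holds for all towers in which $G$ is torsion-free and pro-$p$.}

\medskip
No condition is placed on $\Gamma$, on $\ker\phi$, or on the dimension or Lie algebra of $G$. For instance, if $X$ is a closed hyperbolic $m$-manifold and $p>D(X)$, then $b_k(X_n,\F_p)$ grows sublinearly for $k\neq m/2$ in every faithful torsion-free pro-$p$ tower. The hypothesis $p>D(X)$ cannot be relaxed to $p\geq D(X)$, and some hypothesis on $p$ is needed even for faithful towers of aspherical complexes; see \S4.

The model for the proof is the case $\Gamma=\Z$, $G=\Z_p$. There $p^{\mu}$ is the $p$-part of the content of an Alexander polynomial, and the content of an integer polynomial is at most its Mahler measure (compare \cite{Ue}). For noncommutative $G$ we replace the Mahler measure by the growth rate of torsion homology. Its size shows that $\mu_k=O(1/\log p)$, while the finite global dimension of Iwasawa algebras shows that $\mu_k$ is either zero or at least $1/a(G)$. The argument is short. Both ingredients have precedents, which we describe in \S1.3.

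\subsection{Hyperbolic three-manifolds}

Let $M$ be a complete orientable hyperbolic three-manifold of finite volume. All its $L^2$-Betti numbers vanish. The following conjecture goes back to Calegari and Emerton \cite{CE2,CE3}.

\medskip
\noindent\textbf{Conjecture 1.3.} \emph{In any faithful tower over $M$ we have $b_1(M_n,\F_p)=o(I_n)$. Equivalently, $\tH_1$ has no $p$-torsion.}

\medskip
We check the equivalence in \S3.2. The first form is also a case of the approximation conjecture in prime characteristic discussed in \cite{Lu2}. For the congruence towers of arithmetic manifolds, the second form is part of Conjecture 1.5 of \cite{CE3}. In this setting the combinatorial quantity $D(X)$ can be replaced by a geometric one.

\medskip
\noindent\textbf{Theorem 1.4.} \emph{Fix any faithful tower over $M$.}

\emph{i. We have $\beta_1(\F_p)\leq\mu_1\leq\vol(M)/(6\pi\log p)$.}

\emph{ii. The torsion subgroup of $\tH_1$ has exponent at most $\exp\bigl(a(G)\vol(M)/6\pi\bigr)$.}

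\emph{iii. If $a(G)\vol(M)<6\pi\log p$, then Conjecture 1.3 holds for this tower. More precisely, $\tH_1$ has no $p$-torsion, $\tH_k(\F_p)=0$ for $k\geq2$, and $b_1(M_n,\F_p)=O(I_n^{1-1/d})$.}

\medskip
Since $6\pi\log2>13$, we obtain the following.

\medskip
\noindent\textbf{Corollary 1.5.} \emph{If $p>\exp(\vol(M)/6\pi)$, then Conjecture 1.3 holds for every faithful tower over $M$ with $G$ torsion-free and pro-$p$. If $\vol(M)\leq13$, it holds for all such towers at all primes.}

\medskip
Towers of this kind are plentiful: every $M$ has a finite cover which carries one at every prime (Proposition 4.1). The corollary also extends to many chains of subgroups which are not analytic.

\medskip
\noindent\textbf{Theorem 1.6.} \emph{Let $p>\exp(\vol(M)/6\pi)$, and let $\Gamma_1\supset\Gamma_2\supset\cdots$ be normal subgroups of $p$-power index in $\Gamma=\pi_1(M)$ with trivial intersection. Suppose that every nontrivial element of $\Gamma$ has nontrivial image in some torsion-free $p$-adic analytic quotient of $P=\varprojlim\Gamma/\Gamma_n$. Then}
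\[
\lim_{n\to\infty}\frac{b_1(\Gamma_n,\F_p)}{[\Gamma:\Gamma_n]}=0.
\]
\emph{The supposition holds whenever $P$ is $p$-adic analytic of dimension less than $p-1$.}

\medskip
We do \emph{not} prove Conjecture 1.3 in full. When $G=\PSL_2(\Z_p)$, for example, $a(G)$ is about $p^2/2$, so for a given $M$ Theorem 1.4.iii applies to such towers at only finitely many primes. Some congruence towers which it does cover are listed in \S4.

\subsection{The relation to other approximation theorems}

For an amenable deck group, normalized Betti numbers converge over any field, and the limit was identified by Linnell, L\"uck and Sauer \cite{LLS}. Bergeron, Linnell, L\"uck and Sauer \cite{BLLS} prove convergence in analytic towers, with the error term above, and identify the limit for certain chains built from torsion-free nilpotent quotients. They also exhibit a tower over a link complement in which the rational and mod $p$ limits differ. Calegari and Emerton \cite{CE2} describe the possible growth rates of $b_1(M_n,\F_p)$ for three-manifolds; linear growth is one of the alternatives in their theorem.

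Avramidi, Okun and Schreve computed the mod $p$ limit for right-angled Artin groups \cite{AOS1}. In \cite{AOS2} they compare rational and mod $p$ homology growth for large $p$, with growth measured over the directed set of all finite covers. The appendix of the recent preprint \cite{Si} proves an approximation theorem over any field for RFRS groups, along chains which are cofinal in the prosolvable topology or, under a further hypothesis, in the pro-$p$ topology. An analytic tower is cofinal in the pro-$p$ topology only if the pro-$p$ completion of $\Gamma$ is itself analytic, so these results do not reach a prescribed analytic tower in general.

The integrality of Iwasawa ranks was used by Farkas and Linnell \cite{FL} to prove the Atiyah conjecture for congruence subgroups. The exponential bound on torsion is Gabber's lemma \cite{So}, and its sharpening for three-manifolds is a theorem of L\^e \cite{Le}. It is well known that such bounds make the mod $p$ and rational growth rates close when $p$ is large. Our contribution is to combine them with integrality, which gives exact equality for all torsion-free pro-$p$ towers at once and controls the torsion in completed homology.

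\subsection*{Notation and terminology}

Modules over Iwasawa algebras are finitely generated left modules unless we say otherwise. For an abelian group $A$, we write $A[p^j]$ for the subgroup killed by $p^j$ and $A[p^\infty]$ for the union of these subgroups. The module of $G_n$-coinvariants of a $\Lambda$-module $Q$ is
\[
Q_{G_n}=\Z_p[G/G_n]\otimes_\Lambda Q,
\]
and we put $H_1(G_n,Q)=\mathrm{Tor}_1^\Lambda(\Z_p[G/G_n],Q)$. We abbreviate $\varepsilon_n=I_n^{1-1/d}$. Implied constants may depend on everything except $n$. Homology in negative degrees is zero, and $\log$ is the natural logarithm. A cusped hyperbolic manifold is tacitly replaced by a compact core.

\section{Background material}

The general facts about Iwasawa algebras used here are due to Lazard \cite{La}, Serre \cite{Se} and Brumer \cite{Br}; see \cite{AB} for a survey.

\subsection{Ranks and $\mu$-invariants}

The rings $\Lambda$ and $\Omega$ are Noetherian. If $U\subset G$ is an open uniform subgroup, then $\Z_p[[U]]$ and $\F_p[[U]]$ are Noetherian domains, so they have skew fields of fractions. The rank of a $\Lambda$-module $Q$ is
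\[
\rk_\Lambda Q=\frac{1}{[G:U]}\dim\bigl(\mathrm{Frac}(\Z_p[[U]])\otimes_{\Z_p[[U]]}Q\bigr),
\]
and $\rk_\Omega$ is defined in the same way. Rank is independent of $U$ and additive in short exact sequences, and the ring itself has rank one. Restriction to an open subgroup $H$ multiplies rank by $[G:H]$.

\medskip
\noindent\textbf{Lemma 2.1.1.} \emph{a) The rank of any $\Lambda$-module or $\Omega$-module lies in $a(G)^{-1}\Z$.}

\emph{b) For any $\Lambda$-module $Q$, we have $\rk_\Omega(Q/pQ)=\rk_\Lambda Q+\rk_\Omega\, Q[p]$.}

\medskip
\emph{Proof.} After restricting to a suitable subgroup of index $a(G)$, we may assume that $G$ is torsion-free and pro-$p$. Then $\Lambda$ and $\Omega$ are Noetherian local rings of finite global dimension, so every module has a finite resolution $F_\bullet$ by finite free modules. By additivity its rank is the integer $\sum(-1)^i\rk F_i$, which proves a).

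For b), let $F_\bullet$ be such a resolution of $Q$ over $\Lambda$. Since $\Lambda$ has no $p$-torsion, the homology of $F_\bullet/pF_\bullet$ is $Q/pQ$ in degree zero, $Q[p]$ in degree one, and zero elsewhere. Now take the alternating sum of ranks. $\square$

\medskip
Let $T$ be a $\Lambda$-module killed by a power of $p$. Choose a finite filtration $(T_i)$ whose successive quotients are killed by $p$, and set
\[
\mu(T)=\sum_i\rk_\Omega(T_i/T_{i-1}).
\]
Any two such filtrations have equivalent refinements, so $\mu(T)$ is well defined and additive in short exact sequences. For an arbitrary $\Lambda$-module $Q$, the submodule $Q[p^\infty]$ is finitely generated and hence killed by a power of $p$. We define $\mu(Q)=\mu(Q[p^\infty])$.

\medskip
\noindent\textbf{Lemma 2.1.2.} \emph{Let $Q$ be a $\Lambda$-module, and let $p^e$ be the exponent of $Q[p^\infty]$.}

\emph{a) The number $a(G)\mu(Q)$ is an integer.}

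\emph{b) We have $\rk_\Omega\, Q[p]\leq\mu(Q)\leq e\cdot\rk_\Omega\, Q[p]$.}

\emph{c) If $Q[p]$ has no nonzero submodule of $\Omega$-rank zero, then $e\leq a(G)\mu(Q)$.}

\medskip
\emph{Proof.} Part a) follows from Lemma 2.1.1. For the rest, write
\[
\mu(Q)=\sum_{j=1}^{e}\rk_\Omega\bigl(Q[p^j]/Q[p^{j-1}]\bigr).
\]
Multiplication by $p^{j-1}$ embeds the $j$th quotient in $Q[p]$, and the first quotient is $Q[p]$ itself. This gives b). Each of the $e$ quotients is nonzero, so under the hypothesis of c) each has positive rank, hence rank at least $1/a(G)$. $\square$

\subsection{Growth of coinvariants}

We use the following theorem of Harris \cite{Ha}, in the form proved as Theorem 2.1 of \cite{BLLS}.

\medskip
\noindent\textbf{Theorem 2.2.1 (Harris).} \emph{For a $\Lambda$-module $Q$ and an $\Omega$-module $T$, we have}
\[
\dim_{\Q_p}(Q_{G_n}\otimes_{\Z_p}\Q_p)=I_n\,\rk_\Lambda Q+O(\varepsilon_n),\qquad
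\dim_{\F_p}T_{G_n}=I_n\,\rk_\Omega T+O(\varepsilon_n).
\]

\medskip
The next statement is a standard consequence.

\medskip
\noindent\textbf{Proposition 2.2.2.} \emph{If $T$ is a $\Lambda$-module killed by a power of $p$, then}
\[
\log_p|T_{G_n}|=\mu(T)I_n+O(\varepsilon_n),\qquad \log_p|H_1(G_n,T)|=O(\varepsilon_n).
\]

\emph{Proof.} Suppose first that $pT=0$. The first estimate is then Theorem 2.2.1. Choose an exact sequence $0\to K\to\Omega^r\to T\to0$. We have $H_1(G_n,\Omega)=\Z_p[G/G_n][p]=0$, so
\[
0\to H_1(G_n,T)\to K_{G_n}\to\F_p[G/G_n]^r\to T_{G_n}\to0
\]
is exact. Since $\rk_\Omega K+\rk_\Omega T=r$, the second estimate follows from Theorem 2.2.1 applied to $K$ and $T$.

In general, put $T'=pT$ and $T''=T/pT$. Both estimates follow by induction on the exponent of $T$, using the additivity of $\mu$ and the exact sequence
\[
H_1(G_n,T')\to H_1(G_n,T)\to H_1(G_n,T'')\to T'_{G_n}\to T_{G_n}\to T''_{G_n}\to0.\qquad\square
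\]

We now show that $\mu(Q)$ forces torsion in $Q_{G_n}$, whether or not these groups are finite.

\medskip
\noindent\textbf{Proposition 2.2.3.} \emph{For any $\Lambda$-module $Q$, we have}
\[
\log_p|(Q_{G_n})_{\tors}|\geq\mu(Q)I_n-O(\varepsilon_n).
\]

\emph{Proof.} Set $T=Q[p^\infty]$, $Q'=Q/T$ and $r=\rk_\Lambda Q=\rk_\Lambda Q'$. Choose $e$ with $p^eT=0$. Since $Q'$ has no $p$-torsion, the sequence
\[
0\to T\to Q/p^eQ\to Q'/p^eQ'\to0
\]
is exact, and its last term has a filtration with $e$ quotients isomorphic to $Q'/pQ'$. These have rank $r$ by Lemma 2.1.1.b. Hence $\mu(Q/p^eQ)=\mu(Q)+er$.

Let $r_n$ be the $\Z_p$-rank of $Q_{G_n}$. Coinvariants commute with reduction modulo $p^e$, so Proposition 2.2.2 gives
\begin{eqnarray*}
(\mu(Q)+er)I_n+O(\varepsilon_n)&=&\log_p|Q_{G_n}/p^eQ_{G_n}|\\
&\leq&er_n+\log_p|(Q_{G_n})_{\tors}|.
\end{eqnarray*}
By Theorem 2.2.1 we have $r_n=rI_n+O(\varepsilon_n)$, and the result follows. $\square$

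\subsection{Completed homology}

Let $\widetilde X$ be the universal cover of $X$, and set
\[
C_\bullet=\Lambda\otimes_{\Z[\Gamma]}C_\bullet(\widetilde X,\Z).
\]
This is a bounded complex of finite free $\Lambda$-modules. Since $\Gamma$ surjects onto $G/G_n$, the complex $(C_\bullet)_{G_n}$ is the cellular chain complex of $X_n$ with $\Z_p$-coefficients. Inverse limits of compact modules are exact, so
\[
\tH_k=H_k(C_\bullet),\qquad\tH_k(\F_p)=H_k(C_\bullet/pC_\bullet).
\]
If we replace $X$ by the cover attached to an open subgroup $U\subset G$, then $C_\bullet$ is replaced by its restriction to $\Z_p[[U]]$.

The following combines Theorems 1.1 and 1.4 of \cite{BLLS} with the identification of $\beta_k$ made at the end of their proof. It builds on \cite{Lu1} and \cite{CE1}.

\medskip
\noindent\textbf{Theorem 2.3.1.} \emph{We have}
\[
b_k(X_n,\Q)=\beta_kI_n+O(\varepsilon_n),\qquad b_k(X_n,\F_p)=\beta_k(\F_p)I_n+O(\varepsilon_n),
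\]
\emph{and $\beta_k$ is the $k$th $L^2$-Betti number of the cover of $X$ with deck group $\phi(\Gamma)$.}

\section{Proofs of the main results}

\subsection{Proofs of Theorems 1.1 and 1.2}

\emph{Proof of Theorem 1.1.i.} Multiplication by $p$ is injective on $C_\bullet$, so there is a universal coefficient sequence of $\Omega$-modules
\begin{equation}\label{uc}
0\to\tH_k/p\tH_k\to\tH_k(\F_p)\to\tH_{k-1}[p]\to0.
\end{equation}
Taking ranks and applying Lemma 2.1.1.b gives the formula. By Lemma 2.1.2.b, the rank of $\tH_j[p]$ vanishes if and only if $\mu_j$ does, which gives the second assertion. $\square$

\medskip
\emph{Proof of Theorem 1.1.ii.} Integrality is Lemma 2.1.2.a. Homology does not commute with coinvariants, but cokernels do, so we work with
\[
Q=\mathrm{coker}(\partial:C_{k+1}\to C_k).
\]
The module $\tH_k$ is contained in $Q$, and $Q/\tH_k$ embeds in $C_{k-1}$, which has no $p$-torsion. Therefore $Q[p^\infty]=\tH_k[p^\infty]$ and $\mu(Q)=\mu_k$. The same reasoning on $X_n$ shows that $H_k(X_n,\Z)_{\tors}$ is the torsion subgroup of
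\[
Q_n=\mathrm{coker}\bigl(\partial:C_{k+1}(X_n,\Z)\to C_k(X_n,\Z)\bigr).
\]
Since $Q_{G_n}=Q_n\otimes\Z_p$, Proposition 2.2.3 yields
\[
\log_p|H_k(X_n,\Z)_{\tors}|\geq\mu_kI_n-O(\varepsilon_n).
\]
Dividing by $I_n$ and letting $n\to\infty$ gives the first inequality.

Each $(k+1)$-cell $\sigma$ of $X$ has $I_n$ lifts to $X_n$, and the boundary of each lift has $\ell^1$-norm, and hence Euclidean norm, at most $\|\partial\sigma\|$. Proposition A.1 now gives $|(Q_n)_{\tors}|\leq D_k(X)^{I_n}$, which is the second inequality. $\square$

\medskip
\emph{Proof of Theorem 1.2.} By Theorem 1.1.ii, the nonnegative integer $m=a(G)\mu_k$ satisfies
\[
p^m\leq D(X)^{a(G)}<p.
\]
Thus $\mu_k=0$ for every $k$. Theorem 1.1.i gives $\beta_k(\F_p)=\beta_k$, and we conclude by Theorem 2.3.1. $\square$

\subsection{The torsion in the completed homology of a three-manifold}

We need two published results about a complete orientable hyperbolic three-manifold $M$ of finite volume. The first is that the $L^2$-Betti numbers of its universal cover all vanish \cite{LL}. The second is the hyperbolic case of Theorem 1.1 of \cite{Le}.

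\medskip
\noindent\textbf{Theorem 3.2.1 (L\^e).} \emph{If $\Gamma_1\supset\Gamma_2\supset\cdots$ are normal subgroups of finite index in $\Gamma=\pi_1(M)$ with trivial intersection, then}
\[
\limsup_{n\to\infty}\frac{\log|H_1(\Gamma_n,\Z)_{\tors}|}{[\Gamma:\Gamma_n]}\leq\frac{\vol(M)}{6\pi}.
\]

For the rest of this subsection we fix a faithful tower over $M$. By Theorem 2.3.1 we have $\beta_k=0$ for all $k$. A general module with $\mu=0$ can still have $p$-torsion, and the next proposition excludes this for $\tH_1$. The use of Poincar\'e duality in its proof follows \cite{CE2,CE3}.

\medskip
\noindent\textbf{Proposition 3.2.2.} \emph{We have $\tH_k=0$ for $k\geq2$ and $\tH_k(\F_p)=0$ for $k\geq3$. There is an isomorphism $\tH_2(\F_p)\simeq\tH_1[p]$, and this module has no nonzero submodule of $\Omega$-rank zero.}

\medskip
\emph{Proof.} We may pass to a finite cover and assume that $G$ is uniform. Since $\Gamma$ embeds in $G$ and is not virtually abelian, we have $d\geq2$. Let $R$ be either of the domains $\Lambda$ and $\Omega$, and write
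\[
C^R_\bullet=R\otimes_\Lambda C_\bullet,\qquad H^R_k=H_k(C^R_\bullet).
\]
Then $H^R_0$ is the trivial module $\Z_p$ or $\F_p$. We claim that $H^R_k=0$ for $k\geq3$, and that $H^R_2$ is a torsion-free $R$-module.

If $M$ has cusps, it is homotopy equivalent to a finite two-dimensional complex. Then $H^R_2$ is a submodule of a free module, and the claim is clear.

If $M$ is closed, Poincar\'e duality gives
\[
H^R_{3-i}\simeq H^i\bigl(\mathrm{Hom}_R(C^R_\bullet,R)\bigr),
\]
where right modules are turned into left modules by $g\mapsto g^{-1}$. The right side is the abutment of the universal coefficient spectral sequence with $E_2^{i,j}=\mathrm{Ext}^i_R(H^R_j,R)$. Since $G$ is a Poincar\'e duality group of dimension $d$ \cite{La}, we have $\mathrm{Ext}^i_R(H^R_0,R)=0$ for $i\neq d$, and in particular for $i=0,1$. Hence $H^R_3=0$, and $H^R_2$ embeds in the torsion-free module $\mathrm{Hom}_R(H^R_1,R)$. This proves the claim.

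Now $\tH_2$ is torsion-free over $\Lambda$ and has rank $\beta_2=0$, so it vanishes. The sequence (\ref{uc}) with $k=2$ then identifies $\tH_1[p]$ with the torsion-free $\Omega$-module $\tH_2(\F_p)$. $\square$

\medskip
Since $\beta_1=0$ and $\tH_0=\Z_p$, Theorem 1.1.i reads
\begin{equation}\label{b1}
\beta_1(\F_p)=\rk_\Omega\,\tH_1[p].
\end{equation}
By Proposition 3.2.2 this number vanishes if and only if $\tH_1[p]=0$. So the two forms of Conjecture 1.3 are equivalent.

\medskip
\emph{Proof of Theorem 1.4.} The inequality $\beta_1(\F_p)\leq\mu_1$ follows from (\ref{b1}) and Lemma 2.1.2.b. Because $\phi$ is injective, the subgroups $\phi^{-1}(G_n)$ have trivial intersection. Theorem 1.1.ii and Theorem 3.2.1 therefore give
\[
\mu_1\log p\leq\liminf_{n\to\infty}\frac{\log|H_1(M_n,\Z)_{\tors}|}{I_n}\leq\frac{\vol(M)}{6\pi},
\]
which proves i.

Let $p^e$ be the exponent of the torsion subgroup of $\tH_1$. Proposition 3.2.2 allows us to apply Lemma 2.1.2.c, so $e\leq a(G)\mu_1$. Together with i., this proves ii.

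Under the hypothesis of iii., part ii. gives $p^e<p$, so $\tH_1[p]=0$. Then $\tH_k(\F_p)=0$ for $k\geq2$ by Proposition 3.2.2. Finally $\beta_1(\F_p)=0$ by (\ref{b1}), and the bound on $b_1(M_n,\F_p)$ is Theorem 2.3.1. $\square$

\medskip
Corollary 1.5 is the case $a(G)=1$.

\subsection{Chains which are not analytic}

\emph{Proof of Theorem 1.6.} We regard $\Gamma$ as a dense subgroup of $P$. For an open normal subgroup $U\subset P$, set
\[
f(U)=\frac{b_1(\Gamma\cap U,\F_p)}{[P:U]}.
\]
If $U'\subset U$, then $\F_p[U/U']$ is a successive extension of $[U:U']$ copies of the trivial module, so Shapiro's lemma gives the familiar inequality $f(U')\leq f(U)$ (cf. \S4 of \cite{BLLS}). For a closed normal subgroup $K\subset P$, define $f(K)$ as the infimum of $f(U)$ over all open normal $U\supset K$. By compactness, whenever $K_1\supset K_2\supset\cdots$ are closed normal subgroups with intersection $K$, every such $U$ contains some $K_j$. Hence
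\begin{equation}\label{lim}
f(K)=\lim_{j\to\infty}f(K_j).
\end{equation}
In particular the limit in the theorem exists and equals $f(\{1\})$.

Enumerate the nontrivial elements of $\Gamma$, and for each one choose a torsion-free analytic quotient of $P$ in which it survives. Let $K_j$ be the intersection of the first $j$ kernels, and let $K=\bigcap_jK_j$, so that $\Gamma\cap K=\{1\}$. Each $P/K_j$ is an infinite torsion-free analytic pro-$p$ group. It embeds in some $\GL_N(\Z_p)$ by Theorem 7.19 of \cite{DDMS}, and so defines a tower, not necessarily faithful. By (\ref{lim}) and Theorem 2.3.1, $f(K_j)$ is the invariant $\beta_1(\F_p)$ of this tower, which is an integer by Lemma 2.1.1.a. Therefore $f(K)$ is an integer.

Next choose open normal subgroups $U_1\supset U_2\supset\cdots$ with intersection $K$. The groups $\Gamma'_m=\Gamma\cap U_m$ have trivial intersection, and
\[
b_1(\Gamma'_m,\F_p)\leq b_1(\Gamma'_m,\Q)+\log_p|H_1(\Gamma'_m,\Z)_{\tors}|.
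\]
The first term on the right is $o([\Gamma:\Gamma'_m])$ by L\"uck's approximation theorem \cite{Lu1} and the vanishing of the first $L^2$-Betti number. Theorem 3.2.1 bounds the second term, and we get
\[
f(K)\leq\frac{\vol(M)}{6\pi\log p}<1.
\]
Hence $0\leq f(\{1\})\leq f(K)=0$, as required.

Finally, suppose $P$ is analytic of dimension less than $p-1$. Its finite subgroups have bounded order, so it has a largest finite normal subgroup $\Delta$. As $\Gamma$ is torsion-free, it embeds in $P/\Delta$, and it suffices to show that $P/\Delta$ is torsion-free. Suppose $g\in P/\Delta$ has order $p$. The $p$th cyclotomic polynomial is irreducible of degree $p-1$ over $\Q_p$, so $g$ acts trivially on the Lie algebra. Thus $g$ centralizes an open subgroup and has finitely many conjugates. By Dietzmann's lemma these conjugates generate a finite normal subgroup, contradicting the maximality of $\Delta$. $\square$

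\section{Examples}

We first show that Corollary 1.5 applies, at every large prime, to a fixed manifold in each commensurability class.

\medskip
\noindent\textbf{Proposition 4.1.} \emph{Every complete orientable hyperbolic three-manifold of finite volume has a finite cover $M'$ with the following property. There is an integer $N$ such that, for every prime $p$, there is a faithful tower $\pi_1(M')\to\GL_N(\Z_p)$ with $G$ torsion-free and pro-$p$.}

\medskip
\emph{Proof.} By the theorems of Agol \cite{Ag}, Wise \cite{Wi} and Haglund--Wise \cite{HW}, there is a finite cover $M'$ whose fundamental group embeds in a finitely generated right-angled Artin group $A$. The group $A$ embeds in a right-angled Coxeter group \cite{DJ}, and hence in some $\GL_N(\Z)$.

Given $p$, let $m$ be the order of $\GL_N(\Z/p^2)$. Raising each standard generator to its $m$th power defines an endomorphism of $A$. It takes reduced words to reduced words, so it is injective. Its image lies in the kernel of $\GL_N(\Z_p)\to\GL_N(\Z/p^2)$, which is torsion-free and pro-$p$. $\square$

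\medskip
Next we consider congruence towers. Let $F$ be an imaginary quadratic field of discriminant $d_F$. By Humbert's formula, the covolume of $\PSL_2(\mathcal{O}_F)$ is
\[
v_F=\frac{|d_F|^{3/2}\zeta_F(2)}{4\pi^2}.
\]
For an ideal $\mathfrak{n}$, write $\Gamma(\mathfrak{n})\subset\PSL_2(\mathcal{O}_F)$ for the principal congruence subgroup.

\medskip
\noindent\textbf{Proposition 4.2.} \emph{Let $p\geq5$ split in $F$, and let $\mathfrak{p}$ be a prime above $p$. If $(p^2-1)v_F<12\pi\log p$, then}
\[
b_1(\Gamma(\mathfrak{p}^n),\F_p)=O(p^{2n}),
\]
\emph{and $\varprojlim H_1(\Gamma(\mathfrak{p}^n),\Z_p)$ has no $p$-torsion. This applies to $F=\Q(i)$ with $p=5,13,17$, and to $F=\Q(\sqrt{-3})$ with $p=7,13,19$.}

\medskip
\emph{Proof.} Completion at $\mathfrak{p}$ embeds $\PSL_2(\mathcal{O}_F)$ densely in $\mathrm{SL}_2(\Z_p)/\{\pm1\}$, which we embed in $\GL_3(\Z_p)$ by the adjoint representation. Let $\Gamma$ be the preimage of the upper unipotent subgroup of $\PSL_2(\F_p)$; it has index $(p^2-1)/2$. Its closure $G$ is pro-$p$ of dimension three, and is torsion-free because $p>4$. So $\Gamma$ is the fundamental group of a hyperbolic manifold of volume $(p^2-1)v_F/2$, and the subgroups in its tower are the $\Gamma(\mathfrak{p}^n)$. Now apply Theorem 1.4.iii.

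For the two fields named, $v_F$ equals $0.3053\ldots$ and $0.1691\ldots$, respectively. At the largest primes listed, the inequality reads $87.9\ldots<106.8\ldots$ and $60.8\ldots<111.0\ldots$. Since $(p^2-1)/\log p$ is increasing, it holds at the smaller primes too. $\square$

\subsubsection*{The hypothesis on $p$}

Let $X$ be the wedge of a circle with the complex obtained by attaching a three-cell to $S^2$ by a map of degree $p$. Then $\Gamma=\Z$ and $D(X)=p$. For the tower $\Z\subset\Z_p$ we have $\tH_2=\Omega$, so $\mu_2=1$ and $\beta_2(\F_p)=1$, while $\beta_2=0$. Thus both inequalities of Theorem 1.1.ii can be equalities, and Theorem 1.2 can fail when $p=D(X)$.

There are aspherical examples too. Let $L$ be a connected finite flag complex with $H_1(L,\Z)=\Z/p$, and let $X$ be the Salvetti complex of the associated right-angled Artin group. The proof of Proposition 4.1 provides a faithful tower over $X$ with $G$ torsion-free and pro-$p$. By \cite{AOS1}, the normalized $k$th Betti numbers along any residual chain of normal subgroups converge, over any field, to the reduced Betti number of $L$ in degree $k-1$. So again $\beta_2(\F_p)=1$ and $\beta_2=0$.

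\appendix

\section{Some linear algebra}

For completeness we include the form of Gabber's lemma \cite{So} used in \S3.1.

\medskip
\noindent\textbf{Proposition A.1.} \emph{Let $v_1,\dots,v_s\in\Z^t$ generate a subgroup $L$, and let $|v_i|$ denote the Euclidean norm. Then}
\[
|(\Z^t/L)_{\tors}|\leq\prod_{i=1}^s\max(1,|v_i|).
\]

\emph{Proof.} We may assume that the matrix with columns $v_i$ has rank $r\geq1$. By the Smith normal form, the order of the torsion subgroup is the greatest common divisor of its $r\times r$ minors. It is therefore at most the absolute value of any nonzero such minor. By Hadamard's inequality, that minor is bounded by the product of the norms of the $r$ columns involved. $\square$

\begin{thebibliography}{DDMS}

\bibitem[Ag]{Ag} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).

\bibitem[AB]{AB} K. Ardakov and K. A. Brown, \emph{Ring-theoretic properties of Iwasawa algebras: a survey}, Doc. Math., Extra Vol. Coates (2006).

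\bibitem[AOS1]{AOS1} G. Avramidi, B. Okun and K. Schreve, \emph{Mod $p$ and torsion homology growth in nonpositive curvature}, Invent. Math. 226 (2021).

\bibitem[AOS2]{AOS2} G. Avramidi, B. Okun and K. Schreve, \emph{Homology growth, hyperbolization, and fibering}, Geom. Funct. Anal. 34 (2024).

\bibitem[BLLS]{BLLS} N. Bergeron, P. Linnell, W. L\"uck and R. Sauer, \emph{On the growth of Betti numbers in $p$-adic analytic towers}, Groups Geom. Dyn. 8 (2014); arXiv:1204.3298.

\bibitem[Br]{Br} A. Brumer, \emph{Pseudocompact algebras, profinite groups and class formations}, J. Algebra 4 (1966).

\bibitem[CE1]{CE1} F. Calegari and M. Emerton, \emph{Bounds for multiplicities of unitary representations of cohomological type in spaces of cusp forms}, Ann. of Math. 170 (2009).

\bibitem[CE2]{CE2} F. Calegari and M. Emerton, \emph{Mod-$p$ cohomology growth in $p$-adic analytic towers of 3-manifolds}, Groups Geom. Dyn. 5 (2011).

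\bibitem[CE3]{CE3} F. Calegari and M. Emerton, \emph{Completed cohomology---a survey}, in: Non-abelian fundamental groups and Iwasawa theory, London Math. Soc. Lecture Note Ser. 393, 2012.

\bibitem[DJ]{DJ} M. W. Davis and T. Januszkiewicz, \emph{Right-angled Artin groups are commensurable with right-angled Coxeter groups}, J. Pure Appl. Algebra 153 (2000).

\bibitem[DDMS]{DDMS} J. D. Dixon, M. du Sautoy, A. Mann and D. Segal, \emph{Analytic pro-$p$ groups}, second edition, Cambridge University Press, 1999.

\bibitem[FL]{FL} D. R. Farkas and P. A. Linnell, \emph{Congruence subgroups and the Atiyah conjecture}, in: Groups, rings and algebras, Contemp. Math. 420, 2006.

\bibitem[HW]{HW} F. Haglund and D. T. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008).

\bibitem[Ha]{Ha} M. Harris, \emph{$p$-adic representations arising from descent on abelian varieties}, Compositio Math. 39 (1979); correction, ibid. 121 (2000).

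\bibitem[La]{La} M. Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES 26 (1965).

\bibitem[Le]{Le} T. T. Q. L\^e, \emph{Growth of homology torsion in finite coverings and hyperbolic volume}, Ann. Inst. Fourier 68 (2018).

\bibitem[LLS]{LLS} P. Linnell, W. L\"uck and R. Sauer, \emph{The limit of $\F_p$-Betti numbers of a tower of finite covers with amenable fundamental groups}, Proc. Amer. Math. Soc. 139 (2011).

\bibitem[LL]{LL} J. Lott and W. L\"uck, \emph{$L^2$-topological invariants of 3-manifolds}, Invent. Math. 120 (1995).

\bibitem[Lu1]{Lu1} W. L\"uck, \emph{Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. 4 (1994).

\bibitem[Lu2]{Lu2} W. L\"uck, \emph{Approximating $L^2$-invariants by their classical counterparts}, EMS Surv. Math. Sci. 3 (2016).

\bibitem[Se]{Se} J.-P. Serre, \emph{Sur la dimension cohomologique des groupes profinis}, Topology 3 (1965).

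\bibitem[Si]{Si} \emph{The $\mathbb{F}_p$-Singer conjecture for hyperbolic manifolds}, preprint, arXiv:2612.35185 (2026).

\bibitem[So]{So} C. Soul\'e, \emph{Perfect forms and the Vandiver conjecture}, J. Reine Angew. Math. 517 (1999).

\bibitem[Ue]{Ue} J. Ueki, \emph{$p$-adic Mahler measure and $\Z$-covers of links}, Ergodic Theory Dynam. Systems 40 (2020).

\bibitem[Wi]{Wi} D. T. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Studies 209, Princeton University Press, 2021.

\end{thebibliography}

\end{document}
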